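\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\A}{\mathcal A}
\newcommand{\eps}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\la}{\lambda}
\newcommand{\s}{\sigma}
\newcommand{\fe}{\mathfrak e}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}

\title[Energy cascade for the beam equation]{Energy cascade for the nonlinear beam equation: small-amplitude solutions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the zero solution of the beam equation
$$u_{tt}+\Delta^2u+mu+4u^3=0,\qquad x\in\T^d,$$
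is Lyapunov unstable in the $C^\infty$ topology, for every $d\ge1$ and every $m>0$. Data which are arbitrarily small in any prescribed Sobolev norm give rise to solutions which become arbitrarily large in one fixed Sobolev norm. Moreover, for every $s>2$, that is, in the whole range above the energy space, there are solutions whose $H^s$ norm goes from arbitrarily small to arbitrarily large. Both results hold for all analytic nonlinearities $g(u)=4u^3+O(u^4)$, with at most one exceptional mass. The cascade is driven by a chaotic motion of six low Fourier modes.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{The beam equation and the energy cascade}
We consider
\be\label{beam}
u_{tt}+\Delta^2u+mu+g(u)=0,\qquad x\in\T^d=\R^d/2\pi\Z^d,
\ee
where $m>0$ and $g$ is real analytic near the origin, with
\be\label{g}
g=G',\qquad G(u)=u^4+G_5u^5+G_6u^6+\dots
\ee
Put $\|u(t)\|_s^2=\|u(t)\|^2_{H^s}+\|u_t(t)\|^2_{H^{s-2}}$. The energy controls $\|u(t)\|_2$. Growth of a norm with $s>2$ therefore means that energy moves to high frequencies.

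Eliasson, Gr\'ebert and Kuksin \cite{EGK} constructed many small quasiperiodic solutions of \eqref{beam} for almost every $m\in[1,2]$, and found that for $d\ge2$ some of them are linearly unstable. They connect this with the belief that small solutions behave chaotically. In their conclusions they ask whether such instabilities are related to the energy cascade predicted by wave turbulence theory. We prove that cascades of small solutions do occur, and that chaos in the low modes can drive them.

For positive mass the known long-time results concern stability. By Birkhoff normal form theory \cite{BG}, small smooth solutions of non-resonant equations stay small for very long times. For \eqref{beam} with $d=1$, most $m\in[1,2]$ and large $s$, Feola and Massetti \cite{FM} show that data of size $\eps$ in $H^s$ keep this size for a time of order $\eps^{-cs^{1/3}}$. Almost global stability on generic flat tori is proved in \cite{BFM}.

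The study of cascades from small data has centred on completely resonant equations. For the cubic NLS on $\T^2$, arbitrarily large finite growth is due to Colliander, Keel, Staffilani, Takaoka and Tao \cite{CKSTT}; see also \cite{GK}, and \cite{GG} for irrational tori. Unbounded orbits were recently constructed by Chen \cite{Chen}. For the beam equation on $\T^2$ with $m=0$, Giuliani, Guardia, Martin and Pasquali \cite{GGMP} found chaotic exchanges of energy in a finite set of modes. In finite dimension, density results for unstable elliptic equilibria are proved in \cite{FPSS}; there the Hamiltonian may be perturbed. Our equation is fixed, and its mass detunes every four-wave interaction that could carry energy upwards by much more than the strength of that interaction.

\subsection{Statement of the main results}
We assume throughout that
\be\label{hyp}
5mG_6\ne4 .
\ee
For $g=4u^3$ this is no restriction.

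\begin{theorem}\label{t1}
Let $d\ge1$ and $s_0=1600$. For any $s'\ge2$ and $K>1$ there are a global smooth solution of \eqref{beam} and a time $T>0$ such that
$$\|u(0)\|_{s'}\le K^{-1},\qquad \|u(T)\|_{s_0}\ge K .$$
\end{theorem}

So the orbits issued from any $C^\infty$ neighbourhood of the origin form an unbounded subset of $H^{s_0}\times H^{s_0-2}$. If the same norm is used at both times, we reach the energy space.

\begin{theorem}\label{t2}
Let $d\ge1$. For any $s>2$ and $K>1$ there are a global smooth solution of \eqref{beam} and a time $T>0$ such that
$$\|u(0)\|_{s}\le K^{-1},\qquad \|u(T)\|_{s}\ge K .$$
\end{theorem}

\begin{remark}
1) No arithmetic condition is imposed on $m$. In particular the theorems apply to the typical masses of \cite{EGK,FM}.

2) Our solutions depend on one space variable. So from now on $d=1$.

3) We have not tried to optimise $s_0$.
\end{remark}

The solutions consist of two parts. The first has amplitude $\eps$ and lives on the modes
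$$\A=\{\pm1,\pm2,\pm4\}.$$
Its normal form of order six describes two coupled pendula and has a horseshoe. The second part is much smaller and lives on the multiples of a large prime $N\equiv3\pmod 4$. This choice of $N$ keeps all other modes at rest. Each homoclinic excursion of the low modes gives the high modes a small kick. Choosing the moments of the excursions, we run one detuned four-wave interaction while the others average out. Finally we exhibit a chain of interactions which reproduces itself at three times the frequency.

To steer slow variables by the itinerary of a fast chaotic subsystem is a known idea in Arnold diffusion; see Gelfreich and Turaev \cite{GT}, Br\"annstr\"om and Gelfreich \cite{BrG}, and Gidea, de la Llave and Seara \cite{GLS}. Horseshoes in normal forms of PDEs appear in \cite{GGMP,BGGH}. Normal forms at low regularity which remove only the terms with large divisors are used by Bernier and Gr\'ebert \cite{BeG}.

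\subsection{Complex variables}
Let $\int$ denote the mean value over $\T$. Put $\la_n=\sqrt{n^4+m}=n^2+\delta_n$, and write
$$u=\sum_{n\in\Z}\frac{\xi_ne^{inx}+\bar\xi_ne^{-inx}}{\sqrt{2\la_n}},\qquad
u_t=i\sum_{n\in\Z}\la_n\frac{\xi_ne^{inx}-\bar\xi_ne^{-inx}}{\sqrt{2\la_n}} .$$
Then \eqref{beam} reads $\dot\xi=X_H(\xi):=i\,\p H/\p\bar\xi$, where
$$H=H_2+\int G(u),\qquad H_2=\sum\la_n|\xi_n|^2 .$$
Let $h^s$ be the space with the norm $|\xi|_s^2=\sum\langle n\rangle^{2s}|\xi_n|^2$, where $\langle n\rangle=1+|n|$. Then $\|u\|_s\asymp|\xi|_{s-1}$. By conservation of $H$, smooth data which are small in $h^1$ give global smooth solutions with $|\xi(t)|_1\le C|\xi(0)|_1$.

\smallskip\noindent{\bf Notation.}
We write $\xi^+=\xi$, $\xi^-=\bar\xi$. The monomial $M=\xi_{n_1}^{\s_1}\cdots\xi_{n_p}^{\s_p}$ has \emph{momentum} $\sum\s_in_i$ and \emph{divisor} $\Omega(M)=\sum\s_i\la_{n_i}$. It is \emph{balanced in the shell $k$} if $\sum_{|n_i|=k}\s_i=0$, and \emph{balanced} if this holds for all $k$. The bracket $\{F,F'\}$ is the derivative of $F$ along $X_{F'}$, so $\{M,H_2\}=i\Omega(M)M$.

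\section{Small divisors}

\subsection{Reduction to a small mass}\label{s21}
Fix an integer $\beta\ge1$. It will depend only on $s'$ in Theorem~\ref{t1} and only on $s$ in Theorem~\ref{t2}. Put
$$r=20\beta,\qquad R=16r .$$
For an integer $k\ge1$, the substitution $u(t,x)=k^2v(k^2t,kx)$ gives an equation of the same form, with $(m,G_6)$ replaced by $(k^{-4}m,k^4G_6)$. Condition \eqref{hyp} is preserved. Since $K$ is arbitrary, it suffices to prove the theorems after such a substitution, with $k$ depending on $\beta$, $m$ and $g$.

The functions $\delta_0,\dots,\delta_R$ of $\sqrt m$ are analytic near zero. They are linearly independent, since $\delta_0=\sqrt m$ and the others have distinct branch points. Taking $k$ large we may therefore assume that $m$ is as small as we wish, that $r\sqrt m<1/2$, and that for some $\gamma\in(0,1/4]$
\be\label{nr}
\Big|\sum_{n=0}^Rl_n\delta_n\Big|\ge2\gamma\qquad\text{for all }l\in\Z^{R+1},\quad 0<\sum|l_n|\le r .
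\ee
We may also assume that
\be\label{Ak}
A_j:=\frac{45}{2\la_j^2\la_{2j}}\Big(G_6-\frac4{5j^4}\,\Sigma\Big(\frac m{j^4}\Big)\Big)\ne0\quad(j=1,2),\qquad
\Sigma(m):=\frac{m+5}{2(7m-9)}-\frac15 .
\ee
Indeed, $\Sigma(0)\neq0$, and the rescaled $G_6$ is either zero or large. From now on constants may depend on $\beta$ and on the rescaled equation.

\subsection{Resonant monomials}
A monomial of degree at most $r$ and zero momentum is called \emph{resonant} if $|\Omega|<\gamma$. Since $0<\delta_n\le\sqrt m$, it then satisfies
\be\label{int}
\sum\s_in_i^2=0 .
\ee
Let $N\equiv3\pmod4$ be a large prime. We split $\xi=(c,w,y)$, where $c$ consists of the modes in $\A$, $w$ of those in $N\Z\setminus\{0\}$, and $y$ of all others.

\begin{lemma}\label{lres}
Let $M$ be resonant.

(a) If $M$ has no $y$-factor, then its $c$-part is balanced and has zero momentum. Its $w$-part $\prod\xi^{\s_i}_{Nj_i}$ satisfies $\sum\s_ij_i=\sum\s_ij_i^2=0$.

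(b) $M$ cannot have exactly one $y$-factor.

(c) If $M$ has exactly two $y$-factors, then they have opposite signs $\s$.
\end{lemma}

\begin{proof}
Call $M$ separated if none of its indices satisfies $R<|n|<\sqrt N/2$. Then the large indices contribute $O(1/N)$ to $\sum\s_i\delta_{n_i}$. By \eqref{nr} and \eqref{int}, $M$ is balanced in every shell $k\le R$. In particular its $c$-part contributes nothing to \eqref{int}.

The momentum of the $c$-part is at most $4r$ in modulus. In case (a) it is divisible by $N$, so it vanishes. As $M$ is separated, (a) follows.

Let $q(n)=\operatorname{dist}(n,N\Z)$. If $n$ is the only $y$-index, then $q(n)\le4r$, so $M$ is separated. By \eqref{int} $N$ divides $n$, so $n=0$. This contradicts the balance in the shell $0$.

Suppose that there are exactly two $y$-indices $n,n'$, and that they have the same sign. Then $|q(n)-q(n')|\le4r$, and $q(n)^2+q(n')^2\equiv k\pmod N$, where $k$ comes from the $c$-part and $|k|\le R$. If $q(n),q(n')\ge\sqrt N/2$, then $M$ is separated. Otherwise the congruence is an equality, so $q(n),q(n')\le R$ and again $M$ is separated. Hence $k=0$. Since $-1$ is not a square modulo $N$, both indices are divisible by $N$. So $n=n'=0$, which contradicts the balance in the shell $0$.
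\end{proof}

\subsection{Quartets}
A \emph{quartet} is a list $Y=(j_1,j_2,j_3;j_4)$ of non-zero integers such that
$$j_1+j_2+j_3=j_4,\qquad j_1^2+j_2^2+j_3^2=j_4^2 .$$
The order of $j_1,j_2,j_3$ is disregarded. We also denote by $Y$ the monomial $z_{j_1}z_{j_2}z_{j_3}\bar z_{j_4}$. With $e_j$ the standard basis vectors, put
$$v_Y=e_{j_4}-e_{j_1}-e_{j_2}-e_{j_3},\qquad S_k(Y)=j_1^{-k}+j_2^{-k}+j_3^{-k}-j_4^{-k}.$$
Since $|j_4|$ is the largest modulus,
\be\label{S2}
\max j_i^{-2}\le S_2(Y)\le3\max j_i^{-2}.
\ee
The numbers $1/j_1,1/j_2,1/j_3$ have zero sum. So every quartet has the form
\be\label{par}
Y=k\cdot\big(p(p+q),\,q(p+q),\,-pq;\ D\big),\qquad D=p^2+pq+q^2,
\ee
with coprime $1\le p\le q$ and an integer $k\neq0$. The number $D$ is odd, is prime to $pq(p+q)$, and is not divisible by $9$. We say that $Y$ \emph{meets} a set if one of its entries lies there. By \eqref{par}, only finitely many quartets meet a finite set.

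\begin{lemma}\label{lsep}
(i) Let $\Lambda=\{(-2)^a(-3)^l:a,l\ge0\}$, $j\in\Lambda$ and $Y_0=(-2j,-2j,j;-3j)$. Then $S_2(Y)\ne S_2(Y_0)$ for any other quartet $Y$ meeting $\Lambda$.

(ii) Let $\Lambda_0\subset\Z\setminus\{0\}$ be finite and let $Y_0$ be a quartet. There are $c_0,C>0$ such that for each $l\ge0$ at most $C(l+1)^2$ quartets $Y$ meet $3^l\Lambda_0$, and all of them other than $3^lY_0$ satisfy
$$3^{2l}|S_2(Y)-S_2(3^lY_0)|+3^{7l}|S_7(Y)-S_7(3^lY_0)|\ge c_0 .$$
\end{lemma}

\begin{proof}
(i) In the notation \eqref{par}, $k^2S_2(Y)=2D/(pq(p+q))^2-D^{-2}$. If $(p,q)\ne(1,1)$, then $D$ has a prime factor larger than $3$, which divides the reduced denominator of $S_2(Y)$. But $S_2(Y_0)=25/(18j^2)$. So equality forces $Y=\pm Y_0$, and $-Y_0$ does not meet $\Lambda$.

(ii) If $Y$ meets $3^l\Lambda_0$, then either two of the pairwise coprime numbers $p,q,p+q$ divide an element of $3^l\Lambda_0$, or $D$ divides an element of $3\Lambda_0$. This gives the count. It also shows that $p$ is bounded independently of $l$.

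For a quartet with real entries put $e=\frac12\sum_{i\le3}j_i^{-2}$, $\pi=(j_1j_2j_3)^{-1}$ and $t=\pi^2/e^3\in(0,4/27]$. Then $j_4=-e/\pi$, and Newton's identities give
$$S_2=e(2-t),\qquad S_7=\pi e^2(7+t^3),\qquad S_7^2/S_2^7=t(7+t^3)^2(2-t)^{-7}.$$
The last function is strictly increasing. So $(S_2,S_7)$ determines $t$, $e$, $\pi$, and hence the quartet, continuously. If the assertion failed, a sequence of rescaled quartets $3^{-l}Y\ne Y_0$ would converge to $Y_0$. Along it $q/p$ is bounded, hence so is $q$. Since $3^{-l}Y$ has an entry in $\Lambda_0$, the sequence takes finitely many values. This is a contradiction.
\end{proof}

\section{The normal form}

\subsection{The Birkhoff procedure}
Let $\mathcal P$ be the class of real polynomials whose monomials have zero momentum and coefficients bounded by $C\prod\langle n_i\rangle^{-1}$. It contains $\int u^p$. It is closed under brackets, because the contracted index $k$ is determined by the momentum. Note that this index brings an extra factor $\langle k\rangle^{-2}$. Since $\sum|\xi_n|/\langle n\rangle\le C|\xi|_0$, Young's inequality gives, for $F\in\mathcal P$ homogeneous of degree $p$,
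\be\label{tame}
|X_F(\xi)|_1\le C|\xi|_0^{p-1},\qquad |X_F(\xi)|_s\le C_s|\xi|_0^{p-2}|\xi|_s\quad(s\ge0),
\ee
together with the multilinear versions of these bounds.

For $p=4,\dots,r$ we do the following. If $\sum F_MM$ is the part of degree $p$ of the current Hamiltonian, we compose the Hamiltonian with the time-one flow of
$$\chi_p=\sum_{M\text{ non-resonant}}\frac{F_M}{i\Omega(M)}\,M\ \in\mathcal P .$$
All these divisors are at least $\gamma$ in modulus. So Taylor's formula and \eqref{tame} give the following statement, in which nothing depends on $N$.

\begin{proposition}\label{pB}
There is an analytic symplectic map $\tau$, defined near the origin of $h^0$, such that $H\circ\tau=H_2+Z+\mathcal R$ on $h^1$. Here $Z=Z_4+\dots+Z_r\in\mathcal P$ contains only resonant monomials. The field $X_{\mathcal R}$ is analytic from a ball of $h^0$ to $h^1$ and is $O(|\xi|_0^r)$. For each $s\ge0$,
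\be\label{equiv}
|\tau^{\pm1}(\xi)|_s\le2|\xi|_s\qquad\text{if }|\xi|_0\le c_s .
\ee
\end{proposition}

By \eqref{equiv} it suffices to prove the theorems for the Hamiltonian $H\circ\tau$. Below $\xi$ denotes the new variables.

\subsection{The normal form on the subspace $y=0$}
For $k=1,2,4$ we write
$$\xi_{\pm k}=\sqrt{J_k/2\pm L_k}\;e^{i(\theta_k\pm\varphi_k/2)},\qquad
W_2=\sum_k\frac{L_k^2}{\la_k^2},\qquad W_4=\sum_k\frac{L_k^2}{\la_k^4}.$$

\begin{proposition}\label{pZ}
Let $y=0$ and $\xi_{Nj}=\alpha Nz_j$, where $0<\alpha\le1$ and $c$, $|z|_0$ are bounded. Then
$$Z=Z^c(c)+\alpha^2N^2\sum_jf_{Nj}(c)|z_j|^2+\alpha^4\big(Q(c,z)+Q_0(c,z)\big)+Z'(c,z),$$
$$Q=\sum_Yq_Y\big(a_Y(c)\,Y(z)+\mathrm{c.c.}\big).$$
Here $q_Y$ is the number of orderings of $(j_1,j_2,j_3)$ divided by $|j_1j_2j_3j_4|$. The term $Q_0$ is a real quadratic form in the $|z_j|^2/j^2$ with bounded coefficients, and $Z'$ is $O(\alpha^5)$ together with its gradient. All coefficients are combinations of balanced monomials in $c$ with zero momentum. Moreover:

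(i) $Z^c$ starts at degree four, and its quartic part is a function of $J$ minus $3W_2$. Its part of degree six is a polynomial in $(J,L)$ plus
$$2A_1\operatorname{Re}\big(\xi_1^2\bar\xi_{-1}^2\xi_{-2}\bar\xi_2\big)+2A_2\operatorname{Re}\big(\xi_2^2\bar\xi_{-2}^2\xi_{-4}\bar\xi_4\big).$$

(ii) Put $\omega_n=\delta_n+f_n$. There are real polynomials $\mu(c)$ and $\nu(c)$, independent of $N$, with $\mu(0)=m$ and $\nu(0)=1$, such that
$$\omega_{Nj}=\frac{\mu+O(N^{-2})}{2N^2j^2},\qquad a_Y=\nu+O(N^{-2}),$$
coefficientwise and uniformly in $j$ and $Y$. Up to degree four, each of $\mu$, $\nu$ is a function of $J$ plus a linear combination of $W_2$ and $W_4$. The coefficient of $W_4$ is $72$ in $\mu$ and $90G_6$ in $\nu$.

(iii) As $n\to\pm\infty$, $\omega_n=\sum_{k=2}^7d_k(c)n^{-k}+O(n^{-8})$. The polynomial $d_7$ starts at degree four, with a positive multiple of
\be\label{d7}
\sum_kL_k\Big(\frac{2J_k}{k\la_k}+16k\sum_{l\ne k}\frac{J_l}{\la_l(k^2-l^2)}\Big),\qquad k,l\in\{1,2,4\}.
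\ee
\end{proposition}

The proof is given in Appendix~A. Item (iii) will allow us to tell a quartet $Y$ from its mirror image $-Y$, which has the same divisor.

\section{A horseshoe for the low modes}

\subsection{The reduced Hamiltonian}
A balanced monomial in $c$ with zero momentum depends on the angles only through $\psi_1=2\varphi_1-\varphi_2$ and $\psi_2=2\varphi_2-\varphi_4$. Put
$$L_1=\eps^3(2p_1+p_0),\qquad L_2=\eps^3(2p_2-p_1),\qquad L_4=-\eps^3p_2,$$
so that $L\cdot d\varphi=\eps^3(p_1d\psi_1+p_2d\psi_2+p_0d\varphi_1)$. The flow of $H_2+Z^c$ preserves $J$ and $p_0$. We fix
\be\label{J}
J_1=J_2=2\eps^2,\qquad J_4=2\rho\eps^2,\qquad p_0=0,
\ee
where $\rho>0$ is chosen below. From now on $x$ stands for $(p_1,p_2,\psi_1,\psi_2)$. In the \emph{slow time} $\eps^3t$ it moves with the Hamiltonian $h_\eps=\eps^{-6}(Z^c-\mathrm{const})$. By Proposition~\ref{pZ}(i), $h_\eps=h+O(\eps)$ in every $C^k$ norm on compact sets, where
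$$h=-3W_2+2A_1\cos\psi_1+2\rho A_2\cos\psi_2 .$$
Here and below $W_2$ and $W_4$ are evaluated at $(2p_1,\,2p_2-p_1,\,-p_2)$. In the same way
\be\label{munu}
\mu=\mu_\eps+\eps^6\mu_1(x)+O(\eps^7),\qquad\nu=\nu_\eps+\eps^6\nu_1(x)+O(\eps^7),\qquad d_7=\eps^5\mathfrak d(x)+O(\eps^6),
\ee
with constants $\mu_\eps=m+O(\eps^2)$ and $\nu_\eps=1+O(\eps^2)$. The function $\mathfrak d$ is linear in $(p_1,p_2)$. The function $b=\nu_1-\mu_1/m$ has the form
$$b=b_2W_2+b_4W_4+\operatorname{Re}\big(b'e^{i\psi_1}+\rho b''e^{i\psi_2}\big),\qquad b_4=\frac{18}m(5mG_6-4)\ne0,$$
with coefficients independent of $\rho$.

\subsection{The horseshoe}
In the square $[-1,1]^2$ with coordinates $\chi=(\chi^u,\chi^s)$, a \emph{horizontal curve} is a $C^1$ graph over $\chi^u\in[-1,1]$ with slope at most one in modulus.

\begin{proposition}\label{pH}
There are $\rho>0$, an energy $h_0$, local coordinates $\chi=\chi(p_1,\psi_1)$ on the section $\{\psi_2=0,\ h=h_0\}$, an iterate $F$ of the Poincar\'e map, and disjoint compact sets $V_\pm\subset[-1,1]^2$ with the following properties.

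(H1) On $V_\pm$, $DF$ maps the cone $|d\chi^s|\le|d\chi^u|$ into the cone $|d\chi^s|\le\frac12|d\chi^u|$ and multiplies $|d\chi^u|$ there by at least $4$.

(H2) $F(V_\pm)\subset[-2,2]\times[-\frac12,\frac12]$. Each horizontal curve meets each of $V_\pm$ in an arc whose ends are mapped to the lines $\chi^u=2$ and $\chi^u=-2$.

(H3) Each bi-infinite word of symbols $\pm$ is the itinerary in $V_\pm$ of a unique orbit. Two $\eta$-pseudo-orbits with the same itinerary for $k_1\le k\le k_2$ are, at step $k$, at distance at most $C(\eta+2^{k_1-k}+2^{k-k_2})$. The same holds for all maps $C^1$-close to $F$.

(H4) Let $\gamma_\pm$ be the periodic orbits of the flow with constant itineraries. The time averages $b_\pm$ of $b$ over them are different. The time average of $\mathfrak d$ over $\gamma_-$ is not zero.
\end{proposition}

\begin{proof}
\emph{The case $\rho=0$.} Put $a_k=\la_k^{-2}$, $k_0=2a_2/(4a_1+a_2)\in(0,1)$ and $v=p_1-k_0p_2$. Then $W_2=k_1v^2+k_2p_2^2$ with $k_1,k_2>0$. The momentum $p_2$ is constant, and
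$$\psi_1'=-6k_1v,\qquad v'=2A_1\sin\psi_1,\qquad\psi_2'=\omega-k_0\psi_1',\qquad\omega:=-6k_2p_2 .$$
The saddle of the pendulum $(v,\psi_1)$ gives a hyperbolic periodic orbit $O$. The pendulum has two homoclinic loops, exchanged by $(v,\psi_1)\mapsto(-v,-\psi_1)$. We take $p_2$ so large that $\psi_2'\ne0$ near them.

Let $B_\pm$ be the integrals along the two loops of $b$ minus its mean on $O$. The terms $v^2$ and $\cos\psi_1$ contribute equally to $B_+$ and $B_-$. The term $\sin\psi_1$, a multiple of $v'$, contributes zero. The term linear in $v$ has the coefficient $8b_4a_1(a_1-a_2)k_0p_2\ne0$, and $\int v\,dt$ takes opposite non-zero values on the two loops. Hence $B_+\ne B_-$.

For $m=0$ and $\rho=0$ the three brackets in \eqref{d7} equal $J_1$ times $\frac23$, $\frac{131}{12}$, $\frac{28}5$. On $O$ we then have $L=\eps^3p_2(\frac4{65},\frac{128}{65},-1)$, and the sum \eqref{d7} is not zero. So $\mathfrak d\ne0$ on $O$ for small $m$.

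\emph{Small $\rho>0$.} The Melnikov function of either loop, measured by the energy of the pendulum, is
$$\theta\mapsto-2k_0A_2\int_\R\psi_1'(t)\sin\big(\theta+\omega t-k_0\psi_1(t)\big)\,dt .$$
The integral $\int_\R\psi_1'e^{i(\omega t-k_0\psi_1)}dt$ is analytic in $\omega\in\R$. At $\omega=0$ its modulus is $|e^{2\pi ik_0}-1|/k_0\ne0$. So we can fix a large $p_2$ for which both Melnikov functions have simple zeros. Let $h_0$ be the energy of $O$. By Melnikov's theorem for two degrees of freedom \cite{HM}, for small $\rho>0$ the continuation of $O$ in $\{h=h_0\}$ has a transverse homoclinic orbit near each loop. The integrals $B_\pm$ along these orbits, and the mean of $\mathfrak d$ on $O$, are continuous in $\rho$. We fix $\rho$ so small that still $B_+\ne B_-$ and this mean is not zero.

Now we use the Smale--Birkhoff construction \cite[Ch.~III]{Mos}. Take a small square around the fixed point $O$ of the Poincar\'e map, with the local invariant manifolds as axes. Let $V_\pm$ consist of the points of the square which stay near $O$ for many steps, follow the corresponding homoclinic orbit, and then stay in $[-2,2]^2$ for many steps, $n_*$ steps in all. Let $F$ be the $n_*$-th iterate. If both stays are long, then $V_\pm$ are thin vertical strips and (H1)--(H3) hold.

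Let $\bar b$ be the mean of $b$ on $O$. As the stays grow, the integrals of $b-\bar b$ over $\gamma_\pm$ tend to $B_\pm$, and the periods equal $n_*$ times that of $O$, up to $O(1)$. So $n_*(b_+-b_-)$ has a non-zero limit. The mean of $\mathfrak d$ over $\gamma_-$ tends to its mean over $O$. This gives (H4).
\end{proof}

Consider the orbit homoclinic to $\gamma_-$ with the itinerary $\dots--(+)^\ell--\dots$ By (H3) the integral $\mathcal B$ of $b-b_-$ along it converges. By (H4) it equals a non-zero constant times $\ell$, up to $O(1)$. We fix $\ell$ such that $\mathcal B\ne0$.

\section{Control of the high modes}

\subsection{A priori estimates}
Let $\eps$ be small. Let the prime $N\equiv3\pmod4$ and the number $E$ satisfy
\be\label{param}
N\ge\eps^{-20},\qquad0<E\le\eps^2,\qquad\alpha:=\sqrt E\,N^{-2}\ge\eps^\beta .
\ee
Put
$$T_*=\alpha^{-4},\qquad\fe=\alpha^2N^{-2},\qquad\eta=\alpha^2\eps^{-6}\le\alpha,\qquad z_j=\frac{e^{-iN^2j^2t}\,\xi_{Nj}}{\alpha N}.$$
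We consider a family of solutions depending on a parameter $\vartheta\in[-1,1]$. At $t=0$ we take $y=0$ and a given finitely supported $z$ with $\sum j^2|z_j|^2\le2$. The low modes satisfy \eqref{J}, all $\theta_k$ and $\varphi_1$ vanish, and $x$ lies on the section $\{\psi_2=0,\ h_\eps=h_0\}$ at the point $\chi=(\vartheta,0)$. These solutions are global and smooth, and $|\xi(t)|_1\le C\eps$.

\begin{lemma}\label{lap}
For $0\le t\le T_*$ we have $|y|_0\le C\alpha^{16}$ and $\sum j^2|z_j|^2\le3$. The quantities $J_k$ and $\eps^3p_0$ vary by $O(\alpha^{16})$, and $Z^c(c)$ varies by $O(\alpha^2)$. Moreover
\be\label{zeq}
\dot z_j=i\big(\omega_{Nj}(c)+\fe r_j\big)z_j+\fe\,X_{Q(c,\cdot)}(z)_j+O(\fe\alpha),
\ee
where the $r_j(t)$ are real and uniformly bounded, and the error is measured in $h^0$.
\end{lemma}

\begin{proof}
We have $\eps^r\le\alpha^{20}$. By Lemma~\ref{lres}, the terms of $Z$ with at most two $y$-factors commute with $|y|_0^2$. So
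$$\tfrac d{dt}|y|_0^2\le C|y|_0^3+C\alpha^{20}|y|_0,$$
which gives the first bound. By \eqref{tame}, $(c,w)$ now solves the equations with the Hamiltonian $(H_2+Z)|_{y=0}$ up to an error $O(\alpha^{20})$ in $h^1$. By Lemma~\ref{lres}(a) these equations preserve $J_k$, $\eps^3p_0$, $\sum(Nj)^2|\xi_{Nj}|^2$, and hence also
$$Z|_{y=0}+\sum\delta_{Nj}|\xi_{Nj}|^2=Z^c(c)+O(\alpha^2).$$
So each of these integrals varies by $O(\alpha^{16})$. Equation \eqref{zeq} follows from Proposition~\ref{pZ}, with $r_j$ coming from $Q_0$.
\end{proof}

Thus, while $x$ stays in a fixed compact set, in the slow time
\be\label{xeq}
x'=X_{h_\eps}(x)+\mathsf R,\qquad|\mathsf R|\le C\eta,\qquad|h_\eps(x)-h_0|\le C\eta .
\ee

\subsection{Prescribing the itinerary}
Let $t_k$ be the slow time of the $(kn_*)$-th return to $\{\psi_2=0\}$, and let $\chi_k$ be the point of return. Put $n_0=\lfloor\eps^{-1/2}\rfloor$. The next lemma says that any itinerary can be realised, and that its later symbols have almost no effect on the present state.

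\begin{lemma}\label{lst}
There is $c_1>0$ such that to each word of length $k\le c_1\eps^3T_*$ one can assign a non-empty compact interval of parameters $\vartheta$, with the following properties. The interval of a word contains those of its extensions. For $\vartheta$ in the interval, $\chi_0,\dots,\chi_{k-1}$ has this word as its itinerary. If $l\le k-n_0$, then the value of $z$ at the slow time $t_l$ varies over the interval by at most $\alpha^{10}$.
\end{lemma}

\begin{proof}
Let $\p$ be the derivative in $\vartheta$, taken at fixed time when applied to functions of time. Put $a=(\eps^{-2}J,p_0)$, $\theta=(\theta_1,\theta_2,\theta_4,\varphi_1)$, $\zeta=(w,y)$, and
$$\mathsf D=\eps^{-1}|\p a|+\eps^3|\p\theta|+|\p\zeta|_0 .$$
We claim that in the slow time
\be\label{var}
|\p\mathsf R|\le C\eps(|\p x|+\mathsf D),\qquad\mathsf D'\le C\eps(|\p x|+\mathsf D).
\ee
First consider $H_2+Z^c$. It contributes nothing to $a'$. Its contribution to $\p\theta'$ is $O(\eps^{-1})(|\p a|+|\p x|)$. Its contribution to $\mathsf R$ is a smooth function of $(x,a)$ which vanishes at $a=a(0)$. These terms satisfy \eqref{var}.

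By Lemma~\ref{lres}, $Z-Z^c$ vanishes to second order at $\zeta=0$, and its quadratic part is a Hermitian form in $\zeta$ depending on $c$. Together with $H_2$ this form generates a unitary evolution of $\p\zeta$. All remaining terms of the variational equation are at most
$$C(|\zeta|_0+\eps^{r-1})\,|\p\xi|_0\le C\eps^{19}\cdot\eps^{-2}(|\p x|+\mathsf D).$$
Passing to the slow time, to the coordinates $(x,a,\theta)$ and to the weights in $\mathsf D$ costs at most a factor $C\eps^{-7}$. This proves \eqref{var}.

Let $e_k=h_\eps(x(t_k))-h_0$. Let $F_\eps(\chi,e)$ and $\Theta_\eps(\chi,e)$ be the $n_*$-th return map and return time of $h_\eps$ on the level $h_0+e$. If $\chi_k\in V_\pm$, then by \eqref{xeq}
$$(\chi_{k+1},e_{k+1},t_{k+1})=\big(F_\eps(\chi_k,e_k),\,e_k,\,t_k+\Theta_\eps(\chi_k,e_k)\big)+O(\eta).$$
By \eqref{var} and Gronwall's lemma, this relation may be differentiated in $\vartheta$ with the error
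$$O(\eps)\big(|\p\chi_k|+|\p e_k|+|\p t_k|+\mathsf D(t_k)\big).$$
The same quantity bounds $\mathsf D(t_{k+1})-\mathsf D(t_k)$ from above. Consider the conditions
\be\label{cone}
|\p\chi_k^s|\le|\p\chi_k^u|,\qquad|\p e_k|+\mathsf D(t_k)\le\sqrt\eps\,|\p\chi_k^u|,\qquad|\p t_k|\le C_1|\p\chi_k^u| .
\ee
They hold for $k=0$. Let $C_1$ be large and then $\eps$ small. By (H1), conditions \eqref{cone} imply $|\p\chi^u_{k+1}|\ge3|\p\chi^u_k|$, and then \eqref{cone} for $k+1$.

Suppose that on the interval of a word of length $k$ the point $\chi_k$ traces a horizontal curve and \eqref{cone} holds. By (H2), for either symbol there is a subinterval on which $\chi_k\in V_\pm$ and $\chi_{k+1}$ traces a horizontal curve. This defines the intervals. The bound on $k$ keeps the physical time below $T_*$.

Finally, $|\p\chi^u_l|\le3^{l-k}|\p\chi^u_k|$, and $\chi_k^u$ is monotone in $\vartheta$. By \eqref{cone} and \eqref{zeq}, the variation of $z$ at $t_l$ is at most $C\alpha^{-2}3^{-n_0}\le\alpha^{10}$.
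\end{proof}

\subsection{One excursion}
Let $\Gamma$ be a number such that
\be\label{Gam}
\Gamma\ge\eps^{-1},\qquad E\le\Gamma^{-100},
\ee
and let $\Lambda$ be a set of non-zero integers of modulus at most $\Gamma$. Put $\mathsf T=\Gamma^{15}$ and $\mathsf M=\lceil\eps^3N^2\mathsf T\rceil$.

Our itineraries begin with $(-)^{n_0}$, continue with a sequence of \emph{rounds}
$$(-)^n\ (-)^{n_0}(+)^\ell(-)^{n_0},\qquad0\le n<\mathsf M,$$
and end with $(-)^{n_0}$. A round takes a physical time $O(N^2\mathsf T)$. Its first $n_0$ symbols do not depend on $n$. So, by Lemma~\ref{lst}, the value of $z$ at the start of a round is known up to $\alpha^{10}$ before $n$ is chosen. We may therefore choose $n$ as a function of this value.

Introduce two model paths of $h_\eps$ on the level $h_0$, with $J$ and $p_0$ as in \eqref{J}. Path $0$ is one period of the orbit with the itinerary $\dots--\dots$ Path $1$ is the part $(-)^{n_0}(+)^\ell(-)^{n_0}$ of the orbit with the itinerary $\dots--(+)^\ell--\dots$ Since $2^{-n_0}\ll\eta$, property (H3) and \eqref{xeq} show that during a round the low modes follow $n$ copies of path $0$ and then path $1$. The error is $O(\eta)$ between any two consecutive returns.

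For a quartet $Y$ let $\omega_Y=\omega_{Nj_1}+\omega_{Nj_2}+\omega_{Nj_3}-\omega_{Nj_4}$. By Proposition~\ref{pZ}(ii) and \eqref{S2},
\be\label{omY}
\omega_Y=\frac{S_2(Y)}{2N^2}\big(\mu+O(N^{-2})\big).
\ee
Along path $i$, whose physical duration we denote by $T_i$, put
$$\Phi^i_Y=\int_0^{T_i}\omega_Y\,dt,\qquad A^i_Y=\int_0^{T_i}a_Y\exp\Big(i\int_0^t\omega_Y\,dt'\Big)dt .$$
Finally, let
$$\Omega_Y=\frac{N^2\Phi_Y^0}{T_0},\qquad s_Y=\frac{A_Y^0}{e^{i\Phi_Y^0}-1},\qquad\kappa_Y=A_Y^1-s_Y\big(e^{i\Phi_Y^1}-1\big).$$
If $Y$ meets $\Lambda$, then $\Omega_Y\ge C^{-1}\Gamma^{-2}$ and $|s_Y|\le CN^2\Gamma^2$. We define corrected variables
$$\tilde z_j=z_j-\fe X_{\mathcal S}(z)_j\quad(j\in\Lambda),\qquad\mathcal S=\sum_{Y\text{ meets }\Lambda}q_Y(s_YY+\mathrm{c.c.}).$$
They differ from $z_j$ by $O(\alpha^2\Gamma^2)$.

\begin{lemma}\label{lround}
Uniformly in $Y$, $\kappa_Y=\eps^3(\mathcal B+o(1))$. Suppose that a round starts at $z$. Then at its end, up to a rotation of each coordinate, the corrected variables equal the restriction to $\Lambda$ of
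$$\tilde z+\fe X_{\mathcal K_n}(z)+O(\alpha^3\mathsf T^2),\qquad
\mathcal K_n=\sum_{Y\text{ meets }\Lambda}q_Y\big(\kappa_Ye^{in\Phi_Y^0}Y+\mathrm{c.c.}\big).$$
\end{lemma}

\begin{proof}
We have $T_0\asymp\eps^{-3}$, $T_1\asymp\eps^{-7/2}$ and $\Phi^i_Y=O(T_iN^{-2})$. By \eqref{omY} and Proposition~\ref{pZ}(ii),
$$\kappa_Y=\int_0^{T_1}(\nu-\varkappa\mu)\,dt+O(\eps^{-7}N^{-2}),$$
where the integral is along path $1$, and the constant $\varkappa$ is such that $\nu-\varkappa\mu$ has zero mean on path $0$. By \eqref{munu}, $\nu-\varkappa\mu=\eps^6(b-b_-)+O(\eps^7)$. By (H3) the orbits of $h_\eps$ and $h$ with the same itinerary are $O(\eps)$-close at every return. So the integral equals $\eps^3(\mathcal B+O(\eps n_0))$.

Start the clock at the beginning of the round. Let $U(t)$ multiply $z_j$ by $\exp\big(i\int_0^t(\omega_{Nj}+\fe r_j)\big)$. By \eqref{zeq}, $\hat z(t)=U^{-1}z(t)$ satisfies
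$$\tfrac d{dt}\hat z=\fe X_{Q\circ U}(\hat z)+O(\fe\alpha).$$
So $\hat z=z+O(\alpha^2\mathsf T)$ throughout the round. The phases in $U$ differ from the integrals of $\omega_{Nj}$ along the model paths by $O(\eta\mathsf T)$, uniformly in $j$. Hence at the end of the round
$$\hat z=z+\fe X_{\mathcal Q}(z)+O\big(\alpha^2\mathsf T(\alpha+\eta\mathsf T)\big),\qquad\mathcal Q=\sum q_Y(\mathcal Q_YY+\mathrm{c.c.}),$$
where
$$\mathcal Q_Y=A_Y^0\sum_{k<n}e^{ik\Phi_Y^0}+A_Y^1e^{in\Phi_Y^0}
=\kappa_Ye^{in\Phi_Y^0}+s_Y\big(e^{i(n\Phi_Y^0+\Phi_Y^1)}-1\big).$$
Only quartets meeting $\Lambda$ contribute to the coordinates in $\Lambda$. For them the last term is the coefficient of $q_YY$ in $\mathcal S\circ U-\mathcal S$, up to $O(|s_Y|\eta\mathsf T)$. Since $X_{\mathcal S}(U\hat z)=UX_{\mathcal S\circ U}(\hat z)$, it is cancelled by the correction.
\end{proof}

\subsection{Running a single interaction}
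Write $I_j=|z_j|^2$ and $I=(I_j)_{j\in\Lambda}$.

\begin{proposition}\label{prun}
Assume \eqref{param} and \eqref{Gam}, with $\eps$ small. Let $Y_0$ be a quartet with all entries in $\Lambda$, such that
\be\label{gap}
|\Omega_Y-\Omega_{Y_0}|\ge\Gamma^{-1}\qquad\text{for all }Y\ne Y_0\text{ meeting }\Lambda .
\ee
Let $I^0$ be the actions at the start of a round, and let $0<|\varsigma|\le1$. Suppose that on the segment from $I^0$ to $I^0+\varsigma v_{Y_0}$ the actions of the modes of $Y_0$ are at least $\Gamma^{-1}$. One exception is allowed, for a mode which enters $Y_0$ once and whose action increases.

Then further rounds, of total duration at most $\Gamma^{-2}T_*$, can be chosen so that after them
$$|I-I^0-\varsigma v_{Y_0}|\le\Gamma^{-2}.$$
This can be done at least $\Gamma$ times in succession, with varying $\Lambda$, $Y_0$ and $\varsigma$.
\end{proposition}

\begin{proof}
Let $j_*$ be a mode whose action increases along the segment; we take the exceptional mode if there is one. Put $v=v_{Y_0}$ and $\tilde I_j=|\tilde z_j|^2$, and let $\tilde I^0$ be the initial value of $\tilde I$. Consider
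$$\mathcal F(\tilde z)=|\tilde z_{j_*}|-\Gamma^6|I^\perp|^2,\qquad
I^\perp=\tilde I-\tilde I^0-\frac{\tilde I_{j_*}-\tilde I^0_{j_*}}{v_{j_*}}\,v .$$
This function is invariant under rotations of the coordinates. We stop as soon as $\tilde I_{j_*}\ge\tilde I^0_{j_*}+\varsigma v_{j_*}$. As long as we have not stopped and $\mathcal F$ has not decreased, $|I^\perp|\le C\Gamma^{-3}$ and $I$ is within $C\Gamma^{-3}$ of the segment. We claim that some choice of $n$ then increases $\mathcal F$ in the next round by at least $\fe\eps^3\Gamma^{-6}$.

Since $|\tilde z_{j_*}|$ is convex, for bounded $\Delta$ we have
\be\label{conv}
\mathcal F(\tilde z+\Delta)\ge\mathcal F(\tilde z)+\mathcal L(\Delta)-C\Gamma^6|\Delta|^2 .
\ee
Here $\mathcal L(\Delta)=\operatorname{Re}(\bar e\Delta_{j_*})-\Gamma^6\,d|I^\perp|^2(\Delta)$, where $e=\tilde z_{j_*}/|\tilde z_{j_*}|$, or $e=1$ if $\tilde z_{j_*}=0$. Clearly $\|\mathcal L\|\le C\Gamma^6$.

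We average over $0\le n<\mathsf M$ with the non-negative weights
$$\pi_n=\mathsf M^{-1}\big(1+\cos(n\Phi^0_{Y_0}+\phi)\big).$$
For $Y$ meeting $\Lambda$ the numbers $\Phi^0_Y$ are small and positive. They, and for $Y\ne Y_0$ also $|\Phi^0_Y-\Phi^0_{Y_0}|$, are at least $C^{-1}\Gamma^{13}/\mathsf M$. Summing geometric series we get $\sum\pi_n=1+O(\Gamma^{-13})$ and
$$\sum_n\pi_nX_{\mathcal K_n}(z)=X_{\mathcal K}(z)+O(\eps^3\Gamma^{-13}),\qquad
\mathcal K=q_{Y_0}\operatorname{Re}\big(\kappa_{Y_0}e^{-i\phi}Y_0\big).$$
Within the same error we may replace $X_{\mathcal K}(z)$ by $X_{\mathcal K}(\tilde z)$. The field $X_{\mathcal K}$ moves the actions along $v$, so it preserves $I^\perp$. Its $j_*$-component has modulus at least $C^{-1}\eps^3\Gamma^{-4}\Gamma^{-3/2}$. We choose $\phi$ so that this component has the argument of $e$. Then for some $n$
$$\mathcal L\big(\fe X_{\mathcal K_n}(z)\big)\ge C^{-1}\fe\eps^3\Gamma^{-11/2}.$$
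The error in Lemma~\ref{lround} and the uncertainty $\alpha^{10}$ in $z$ change $\mathcal F$ by at most
$$C\Gamma^6\alpha^3\mathsf T^2=C\fe\sqrt E\,\Gamma^{36}\le C\fe\eps^3\Gamma^{-11}.$$
The quadratic term in \eqref{conv} is smaller still. This proves the claim.

Since $\mathcal F$ is bounded above, we stop after at most $C\Gamma^9/\fe$ rounds. The last of them changes the corrected actions by $O(\fe)$, so the final estimate holds. The time used is at most
$$C\Gamma^{24}N^2/\fe=C\Gamma^{24}ET_*\le\Gamma^{-2}T_* .$$
So $\Gamma$ successive applications stay within the range of Lemma~\ref{lst}.
\end{proof}

\section{Proofs of Theorems \ref{t2} and \ref{t1}}

We use that, with constants depending only on $s$,
\be\label{norm}
|w|^2_{s-1}\asymp\alpha^2N^{2s}\sum|j|^{2s-2}I_j,
\ee
and that initially $|\xi|_{s-1}\le C\eps+|w|_{s-1}$. We also use that for large $N_0$ the interval $[N_0,2N_0]$ contains at least $C^{-1}N_0/\log N_0$ primes $N\equiv3\pmod4$.

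\subsection{Proof of Theorem \ref{t2}}
Put $A=20+50/(s-2)$ and $\beta=\lceil As\rceil+1$. Fix a large integer $B$. For small $\eps$ take $N\in[\eps^{-A},2\eps^{-A}]$ and
$$\alpha=(5/2)^{-B(s-2)}N^{-s},\qquad E=\alpha^2N^4,\qquad\Gamma=\eps^{-1}.$$
Then \eqref{param} and \eqref{Gam} hold. Let $\Lambda=\{(-2)^a(-3)^l:a,l\ge0,\ a+l\le B\}$. For $0\le l\le B$ define the vector $I^{(l)}$ by
$$I^{(l)}_j=9^{-B}\,2^a\binom{B-l}a\quad\text{for }j=(-2)^a(-3)^l,\quad0\le a\le B-l,$$
its other components being zero. Then $\sum j^2I^{(l)}_j=1$. Let $Y_j=(-2j,-2j,j;-3j)$. Pascal's rule gives
$$I^{(l+1)}=I^{(l)}+\sum_jI^{(l+1)}_{-3j}\,v_{Y_j},\qquad j=(-2)^a(-3)^l,\quad0\le a<B-l,$$
and all partial sums on the right have non-negative components.

We start from the actions $I^{(0)}_j+\iota$, $j\in\Lambda$, where $\iota^{-1}=\sum_\Lambda|j|^{2s-2}$. Finitely many quartets meet $\Lambda$. So for small $\eps$ each $Y_j$ satisfies \eqref{gap}, by Lemma~\ref{lsep}(i) and \eqref{omY}. We apply Proposition~\ref{prun} to the terms of the sums above, one after another. All actions in $\Lambda$ stay above $\iota/2$, and we arrive at $I_j=I^{(B)}_j+\iota+o(1)$.

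The vector $I^{(0)}$ is supported in $|j|\le2^B$, and $I^{(B)}$ at $|j|=3^B$. By \eqref{norm}, $|\xi|_{s-1}$ is initially at most $C\eps+C(4/5)^{B(s-2)}$ and finally at least $C^{-1}(6/5)^{B(s-2)}$. Here $C$ does not depend on $B$. In view of \eqref{equiv} the theorem follows. \qed

\subsection{Proof of Theorem \ref{t1}}
The chain above leads only from the frequency $2^BN$ to $3^BN$. Now we need a chain which starts from a fixed set of indices $j$ and never ends.

\smallskip\noindent\emph{Step 1: a self-reproducing set.}
Let $\mathcal N=\{3,4,5,6,7,10,13\}$. Consider the following ten quartets, read row by row:
\be\label{net}
\begin{array}{llll}
(4,\mathbf{12},-3;13),&(6,12,-4;\mathbf{14}),&(14,14,-7;\mathbf{21}),&(5,\mathbf{20},-4;21),\\
(20,20,-10;\mathbf{30}),&(10,10,-5;\mathbf{15}),&(15,30,-10;\mathbf{35}),&(14,35,-10;\mathbf{39}),\\
(12,12,-6;\mathbf{18}),&(6,6,-3;\mathbf 9).&&
\end{array}
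\ee
In each of them the bold entry occurs once. Every other entry is, up to sign, an element of $\mathcal N$ or an earlier bold entry. The bold entries include all of
$$3\mathcal N=\{9,12,15,18,21,30,39\}.$$
After each quartet we insert its negative. This gives a list $\mathcal Y$ of twenty quartets. Let $\Lambda_0$ be the set of their entries.

\smallskip\noindent\emph{Step 2: the parameters.}
Let $N_0=\eps^{-20}$. Let $B$ be the least integer with $\mathsf L:=3^B\ge(2N_0)^{s'}$, so that $B=O(\log\eps^{-1})$. Put
$$\Gamma=\mathsf L^{31},\qquad E=\Gamma^{-100},\qquad\beta=\lceil32000\,s'\rceil .$$
For small $\eps$, \eqref{param} and \eqref{Gam} hold for every $N\in[N_0,2N_0]$. We claim that the prime $N$ can be chosen there so that \eqref{gap} holds with $\Lambda=3^l\Lambda_0$ for all $Y_0\in3^l\mathcal Y$ and all $0\le l<B$.

Let $Y\ne Y_0$ meet $3^l\Lambda_0$, and let $c_0$ be the constant of Lemma~\ref{lsep}(ii), common to the twenty quartets. If $|S_2(Y)-S_2(Y_0)|\ge\frac12c_09^{-l}$, then \eqref{gap} follows from \eqref{omY}. Otherwise
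$$|S_7(Y)-S_7(Y_0)|\ge\tfrac12c_03^{-7l},$$
and by \eqref{S2} all entries of $Y$ have modulus at least $C^{-1}3^l$. Let $\bar d_k$ be the mean of $d_k$ along path $0$. It does not depend on $N$, and $|\bar d_7|\ge C^{-1}\eps^5$ by \eqref{munu} and (H4). By Proposition~\ref{pZ}(iii),
$$3^{7l}N^5(\Omega_Y-\Omega_{Y_0})=P(N)+O(N^{-1}),\qquad
P(N)=3^{7l}\sum_{k=2}^7\bar d_k\big(S_k(Y)-S_k(Y_0)\big)N^{7-k}.$$
The polynomial $P$ has degree at most five, and $|P(0)|\ge C^{-1}\eps^5$. So its maximum modulus on $[N_0,2N_0]$ is also at least $C^{-1}\eps^5$. By the Remez inequality, the subset of $[N_0,2N_0]$ where $|P|<\eps^6$ consists of at most five intervals, of total length $O(\eps^{1/5}N_0)$. There are $O(B^3)$ triples $(l,Y_0,Y)$. Hence some prime $N\equiv3\pmod4$ avoids all these intervals. For this $N$,
$$|\Omega_Y-\Omega_{Y_0}|\ge\tfrac12\eps^6N^{-5}\mathsf L^{-7}\ge\Gamma^{-1},$$
as claimed.

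\smallskip\noindent\emph{Step 3: the cascade.}
Initially let $I_j=a_0$ for $j\in\pm\mathcal N$ and $I_j=0$ otherwise, where $a_0$ is fixed by $\sum j^2I_j=1$. For $l=0,\dots,B-1$ we go through the list $3^l\mathcal Y$, with $\Lambda=3^l\Lambda_0$. Call a mode \emph{filled} if it lies in $\pm3^l\mathcal N$, or is the bold entry of a quartet already treated at this level.

Suppose that all filled modes have actions at least $a$, where $2\Gamma^{-1}\le a\le a_0$. Apply Proposition~\ref{prun} to the next quartet with $|\varsigma|=a/4$, choosing the sign so that the action of the bold mode increases. The other modes of this quartet are filled and lose at most $a/2$, so the proposition applies. Afterwards all filled modes, including the new one, have actions at least $a/4-\Gamma^{-2}\ge a/5$.

After twenty steps the modes $\pm3^{l+1}\mathcal N$ are filled, and we pass to the next level. There are $20B\le\Gamma$ steps in all. Since $5^{20}<3^{30}$, throughout the process we may take $a\ge a_0\mathsf L^{-30}\ge2\Gamma^{-1}$.

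At the end the mode $j=3\mathsf L$ has action at least $a_0\mathsf L^{-30}$. Since $\alpha N^2=\mathsf L^{-1550}$, relation \eqref{norm} gives
$$|\xi(T)|_{s_0-1}\ge C^{-1}\mathsf L^{s_0-1566},\qquad
|\xi(0)|_{s'-1}\le C\big(\eps+N^{s'-2}\mathsf L^{-1550}\big).$$
As $\eps\to0$, the first bound tends to infinity and the second to zero. In view of \eqref{equiv} the theorem is proved. \qed

\section{Conclusions}
For typical $m$ the origin of \eqref{beam} is accumulated by KAM tori and, at least for $d=1$, is stable for very long times. We have seen that it is nevertheless unstable. This is so already for $d=1$, where all the tori of \cite{EGK} are linearly stable. The hyperbolicity which we use is not the one found in \cite{EGK}. It appears at order six, on a set of modes which is not admissible in their sense.

The growth obtained here is finite, since the solution depends on $K$. We do not know whether a single small solution can be unbounded in some $H^s$. Our normal form holds only for times polynomial in $\eps^{-1}$, so this would need a further idea. We also leave open whether Theorem~\ref{t1} holds for every $s_0>2$, and whether the results extend to nonlinearities depending on $x$ and to the case $5mG_6=4$.

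\appendix
\section{Proof of Proposition \ref{pZ}}

The equations $\sum\s_ij_i=\sum\s_ij_i^2=0$ in non-zero integers have no solutions with one or three terms. With two terms they give $|z_j|^2$. With four terms they give $|z_j|^2|z_{j'}|^2$, the quartets and their conjugates. So the general form of $Z$ follows from Lemma~\ref{lres}(a) and the inclusion $Z\in\mathcal P$.

\subsection*{A formula for the brackets}
A \emph{leg} is a factor $\xi_n^\s/\sqrt{2\la_n}$. It has frequency $\s\la_n$ and momentum $\s n$. For an ordered tuple $T$ of legs, let $m_T$ be their product, $\Omega_T$ their total frequency and $k_T$ their total momentum. For $p=4,5$, with $G_4=1$, direct differentiation gives
\be\label{br}
\Big\{\int u^{p'},\chi_p\Big\}=pp'G_p\sum_{T,T'}\frac{m_Tm_{T'}}{2\la_{k_T}}\Big(\frac1{\Omega_T-\la_{k_T}}-\frac1{\Omega_T+\la_{k_T}}\Big).
\ee
Here $T$ has $p-1$ legs, $T'$ has $p'-1$ legs, $k_T+k_{T'}=0$, and fractions with denominators of modulus less than $\gamma$ are omitted.

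Let $\Pi$ denote the resonant part. We have
$$Z_6=\Pi\Big(G_6\int u^6+\frac12\Big\{\int u^4+Z_4,\chi_4\Big\}\Big).$$
The bracket $\{Z_4,\chi_4\}$ contains no monomial with $\Omega=0$. So the coefficient of such a monomial in $Z_6$ is read off from
\be\label{Z6}
G_6\int u^6+8\sum_{T,T'}\frac{m_Tm_{T'}}{\Omega_T^2-\la_{k_T}^2},
\ee
where a term is modified as in \eqref{br} when a fraction is omitted.

\subsection*{Item (i)}
With $I_n=|\xi_n|^2$, on the modes $\A$ we have
$$Z_4=3\Big(\sum\frac{I_n}{\la_n}\Big)^2-\frac32\sum\frac{I_n^2}{\la_n^2},\qquad I_k^2+I_{-k}^2=\tfrac12J_k^2+2L_k^2 .$$
This gives the quartic part. The only balanced monomials of degree six with zero momentum which depend on the angles are the two listed in (i) and their conjugates.

The first has two legs $\mathsf a$ with frequency and momentum $(\la_1,1)$, two legs $\mathsf b$ with $(-\la_1,1)$, a leg $\mathsf c$ with $(\la_2,-2)$, and a leg $\mathsf d$ with $(-\la_2,-2)$. There are ten splittings into two triples. The triple containing $\mathsf c$ is $\mathsf{cda}$ or $\mathsf{cdb}$ in four of them, $\mathsf{cab}$ in four, and $\mathsf{caa}$, $\mathsf{cbb}$ in one each. No fraction is omitted, by \eqref{nr}. The sum of $(\la_{k_T}^2-\Omega_T^2)^{-1}$ over the splittings is
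$$\frac4{80}-\frac4{16}+\frac1{m-(\la_2+2\la_1)^2}+\frac1{m-(\la_2-2\la_1)^2}=\Sigma(m).$$
The legs have $180$ orderings, and their product carries the factor $(8\la_1^2\la_2)^{-1}$. So \eqref{Z6} gives the coefficient $A_1$ of \eqref{Ak}. Doubling the indices gives $A_2$.

\subsection*{Item (ii)}
Let $\mathbf Y$ be either $|\xi_{Nj}|^2$ or the monomial in the $\xi_{Nj}$ given by a quartet. Let $p\in\{2,4\}$ be its degree. Call a monomial $M$ \emph{low} if it has zero momentum, degree at most $r-p$, and $\sum|n_i|\le4r$. For $F\in\mathcal P$ let $F^{\mathbf Y}$ be the sum of the low $M$, each multiplied by the coefficient of $\mathbf YM$ in $F$ and divided by the coefficient of $\mathbf Y$ in $\int u^p/p!$. The following hold for the coefficients of low monomials, uniformly in $\mathbf Y$.

1. $(\int G(u))^{\mathbf Y}=\int G^{(p)}(u)$, by Taylor's formula.

2. $\{F,F'\}^{\mathbf Y}=\{F^{\mathbf Y},F'\}+\{F,F'^{\,\mathbf Y}\}+O(N^{-2})$ for $F,F'\in\mathcal P$. Indeed, no proper part of $\mathbf Y$ has zero momentum. So if the factors of $\mathbf Y$ are shared between $F$ and $F'$, then the contracted index has modulus at least $N-4r$. In the other terms the bound $\sum|n_i|\le4r$ is inherited by both factors.

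3. $\Omega(\mathbf YM)=\Omega(M)+O(N^{-2})$. By \eqref{nr}, $\mathbf YM$ is resonant if and only if $M$ is balanced.

Put $f=\int G^{(p)}(u)$. By induction on the steps of the Birkhoff procedure, these facts give $Z^{\mathbf Y}=Z^\flat+O(N^{-2})$. Here $Z^\flat$ is the derivative at $\mathsf t=0$ of the result of the same procedure, applied formally to $H+\mathsf tf$, where $\mathsf t$ is given degree $p$. We set $\mu=m+Z^\flat$ for $p=2$ and $\nu=Z^\flat/24$ for $p=4$, both restricted to the modes $\A$. This gives the formulas for $\omega_{Nj}$ and $a_Y$.

Differentiating the Lie transforms in $\mathsf t$, we get $Z^\flat=f\circ\tau+\{H_2+Z,\Psi\}$ for some formal series $\Psi$. On low monomials $\Pi$ is the averaging over the rotations of the shells, and these preserve $H_2+Z$. Hence
$$Z^\flat=\Pi(f\circ\tau)+\{Z,\Pi\Psi\}.$$
On the modes $\A$ the last bracket has no terms of degree at most four, since $Z_4$ and the quadratic part of $\Pi\Psi$ depend only on the actions.

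Write $f=\sum f^{(k)}\int u^k$. Up to degree two, $\Pi(f\circ\tau)$ is a function of $J$. Its quartic part is
$$f^{(4)}Z_4+f^{(1)}\Pi\Big\{\int u,\chi_5\Big\}+f^{(2)}\Pi\Big\{\int u^2,\chi_4\Big\}.$$
By \eqref{br}, $\Pi\{\int u,\chi_5\}=-5G_5Z_4/m$. In the last bracket $\Omega_T=\pm\la_{k_T}$, so one fraction is omitted and each term of \eqref{br} equals $-2\la_{k_T}^{-2}m_Tm_{T'}$. Symmetrising over the four legs gives $2\p_mZ_4$, which is a function of $J$ plus $6W_4$. Finally, $f^{(2)}=12$ for $p=2$ and $f^{(2)}=360G_6$ for $p=4$. This proves (ii).

\subsection*{Item (iii)}
Consider monomials with two indices of the form $\pm n+\mathrm{const}$, the other indices being fixed. In $\int G(u)$ their coefficients are analytic functions of $1/n$ near zero. This property is preserved by brackets. It is also preserved by division by $\Omega$, which is either independent of $n$ or has a pole at $1/n=0$. So $\omega_n$ has the stated expansion, and $d_7$ comes from its odd part in $n$.

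The terms of $\omega_n$ of degree less than four in $c$ are even in $n$. The quartic terms are given by \eqref{Z6}. If both legs with index $n$ are in the same triple, the contribution is even. Otherwise one triple consists of $\xi_n$ and a pair of legs from $\A$, of total frequency $\Omega$ and total momentum $q$. For $q=0$ the contribution is again even. For $q\ne0$ the other triple contains the conjugate pair. Adding the term in which the two pairs are exchanged, we get $\la_n^{-1}$ times
$$\sum_\pm\frac1{(\la_n\pm\Omega)^2-\la_{n\pm q}^2}=\frac3{4n^4}\Big(1+\frac\Omega{nq}+O(n^{-2})\Big).$$
A pair of distinct legs has two orderings in each triple. So the quartic part of $d_7$ is a positive multiple of
$$\sum_{a\in\A}\frac{I_a^2}{\la_a^2}\,\frac{\la_a}a
+4\sum_{\substack{a,a'\in\A,\ a<a'\\ a+a'\ne0}}\frac{I_aI_{a'}}{\la_a\la_{a'}}\Big(\frac{\la_a+\la_{a'}}{a+a'}+\frac{\la_a-\la_{a'}}{a-a'}\Big).$$
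The expression in the last brackets equals $2(a\la_a-a'\la_{a'})/(a^2-a'^2)$. Substituting $I_{\pm k}=J_k/2\pm L_k$ gives \eqref{d7}. \qed

\end{document}
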